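\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Torus bubbles and sticky spheres\\ in a weighted isoperimetric problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider clusters of immiscible fluids in $\R^n$, $n\ge3$, with surface tensions close to the degenerate values at which one host fluid wets all other interfaces. At the degenerate values the minimizers are arbitrary packings of balls. We show that a weak adhesion selects the packing, and we identify the global minimizers exactly whenever the selected packing is stress-free. In particular, for an open set of tensions and volumes, the unique least-energy cluster of three fluids in $\R^3$ is a torus bubble: one fluid fills a solid torus and all interfaces are spherical. In this range of parameters, this answers questions raised by Delbary. For any number of fluids in $\R^3$ we find the second order term of the energy, which extends Del Nin's sticky-disk limit from the plane to space.
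\end{abstract}

\section{Introduction}

Two liquids which do not mix meet along an interface whose cost per unit area depends on the pair. A compound drop made of several such liquids is modelled by a partition of $\R^n$ into phases $\Omega_a$, all but one of prescribed finite volume, which minimizes
\begin{equation}\label{weighted}
\sum_{a<b}\sigma_{ab}\,\HH(\partial^*\Omega_a\cap\partial^*\Omega_b).
\end{equation}
The surface tensions $\sigma_{ab}>0$ are material constants. The energy is lower semicontinuous exactly when they obey the triangle inequalities \cite{white}. When these are strict, a minimizer exists for any volumes \cite{morgan}.

For equal tensions this is the soap bubble problem. The double bubble theorem was proved in \cite{hmrr,reichardt}. Milman and Neeman \cite{mn} showed that minimizers with at most $n$ bubbles have spherical interfaces and connected chambers. Recent preprints \cite{wang,s1,s2,s3} establish Sullivan's conjecture that the standard cluster is optimal for up to $n+1$ bubbles. For unequal tensions, Lawlor \cite{lawlor} solved the problem with two bubbles. Neither standard clusters nor weighted double bubbles have a chamber with a handle.

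With three bubbles something new can happen. A standard triple bubble is in equilibrium only if the six tensions are the edge lengths of a Euclidean tetrahedron. Delbary \cite{delbary} recently computed an example in which they are not, and found a \emph{torus bubble}, in which one fluid forms a ring around a double bubble of the other two. He leaves open whether this cluster is a minimizer, even a local one. He also asks for a proof that its interfaces are spherical and that it has the two planes of symmetry seen numerically, and for an analytic description. We know of no earlier proof that a chamber of a least-energy cluster can be a solid torus. Our aim is to give one, and more generally to determine the minimizers for an open set of non-Euclidean tensions.

\subsection*{The degenerate problem}

We single out one phase $L$, the \emph{host}, and call the others $E_i$, $i\in I$. In the \emph{free case} $I=\{1,\dots,N\}$, and the host is the unbounded phase. In the \emph{shell case} $I=\{0,1,\dots,N\}$, the unbounded phase is $E_0$, and the host is a shell of positive volume containing $N$ cores. We write the tension between $E_i$ and $L$ as $s_i>0$, and the tension between $E_i$ and $E_j$ as
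$$\sigma_{ij}=s_i+s_j-\vep_{ij}.$$
With $\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j$, the energy \eqref{weighted} becomes
\begin{equation}\label{energy}
\EE(E)=\sum_{i\in I}s_iP(E_i)-\sum_{i<j}\vep_{ij}\,\HH(\Sigma_{ij}).
\end{equation}

Our starting point is an observation of Alama, Bronsard, Lu and Wang \cite{ablw}, made for three phases in the plane. When equality holds in a triangle inequality, the weighted perimeter is a sum of ordinary perimeters. The minimizers are then nested or disjoint balls in arbitrary position, and a term of lower order decides where the balls go. In \cite{ablw} that term is nonlocal. Here the degenerate case is $\vep_{ij}=0$, and the lower order term is the adhesion in \eqref{energy}.

\subsection*{Effects of adhesion}

For small $\vep_{ij}>0$ the triangle inequalities are strict. The tensions are not Euclidean once $|I|\ge3$, since the three angles at the vertex $L$ of a would-be tetrahedron are all close to $\pi$.

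In Section 2 we describe explicit clusters, called \emph{assemblies}, made of slightly overlapping balls whose overlaps are cut by spherical caps. Theorem~\ref{spherical} shows that minimizers which converge to a stress-free packing are exactly assemblies once the adhesion is small. Theorem~\ref{complete} treats the case where the balls can be made mutually tangent with affinely independent centers. The minimizer is then unique, and every pair of chambers is in contact.

For any number of chambers in $\R^3$, Theorem~\ref{second} shows that the limit packing maximizes a weighted number of tangencies. For equal droplets this is the contact number of the sticky sphere model. The closest earlier result is due to Del Nin \cite{delnin}, who proved the corresponding statement for the free case in the plane, with $s_i=1$ and $\vep_{ij}=\vep$.

\subsection*{Torus bubbles}

Take two cores which fit side by side in their shell with room to spare. Under weak adhesion each core sticks to the other and to the outer surface, and the host is left to fill a solid torus. Corollary~\ref{torus} proves that this is the unique global minimizer, with the spherical interfaces and the symmetries observed in \cite{delbary}. By Lawlor's theorem, three is the least number of fluids for which this can occur.

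Our results are perturbative, and the threshold for $\vep_{ij}$ is not explicit. They do not cover the particular numbers in \cite{delbary}, which in our notation are $s_i=1$, $\vep_{ij}=0.2$ and three equal volumes. For those volumes two round cores do not fit in the shell, and minimality remains open.

\subsection*{On clusters}

Throughout, $n\ge3$, $\Sp$ is the unit sphere of $\R^n$, $\omega_n$ is the volume of the unit ball, and $|\vep|=\max\vep_{ij}$. A cluster is a family of disjoint sets of finite perimeter, and null sets are ignored. We put $\wh E_i=E_i$ for $i\ge1$ and $\wh E_0=\R^n\setminus E_0$. A cluster is \emph{admissible} if $|\wh E_i|=m_i$ for given $m_i>0$.

Besides existence and Lawlor's theorem, we use two standard facts. First, sets of fixed volume whose perimeters tend to that of the ball converge to a ball in $L^1$, after translation \cite{fmp}. Second, $(\Lambda,t_0)$-minimizers of perimeter satisfy uniform density estimates. If they converge in $L^1$ to a set with smooth boundary, then their boundaries converge locally in $C^1$ \cite[Chapters 21 and 26]{maggi}.

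\subsection*{Methods}

We never use regularity of the contact regions. Instead we cut a minimizer into double bubbles, one for each contact, and apply Lawlor's theorem to each. The cuts must cost less than the energy stored in the deformation of the spheres, which we measure by Fuglede's expansion \cite{fuglede}. To achieve this we show that each contact is almost a surface of revolution, by averaging over its meridian sections. This step is a local, quantitative relative of the symmetry argument in \cite{lawlor}. The description of assemblies by quadratic functions follows the spherical Voronoi partitions of \cite{mn}.

\section{The model configurations}

For centers $o_i$ and radii $r_i$, we put $k_i=1/r_i$ if $i\ge1$ and $k_0=-1/r_0$, and define
$$\psi_i(x)=\tfrac12k_i\left(|x-o_i|^2-r_i^2\right),\qquad B_i=\{\psi_i<0\}.$$
We call each $B_i$ a ball, although $B_0$ is the exterior of one. On $\partial B_i$ the outer unit normal is $\nabla\psi_i$. We always have $r_i<r_0$ for $i\geq1$, so that $k_i+k_j>0$ for $i\ne j$.

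\subsection{Pattern 1: A packing of balls}

A \emph{packing} is an admissible cluster of balls. Its \emph{contact graph} $G$ consists of the pairs $ij$ for which $B_i$ and $B_j$ are tangent, that is, $|o_i-o_j|=|k_i^{-1}+k_j^{-1}|$. The packing is \emph{stress-free} if the differentials of the functions $(o_l)_{l\in I}\mapsto|o_i-o_j|^2$, $ij\in G$, are linearly independent. This holds whenever the centers are affinely independent.

We assume from now on that a packing exists, which is automatic in the free case. All packings have the same energy $\EE_*=\sum_in\,s_i\,\omega_n^{1/n}m_i^{(n-1)/n}$. By \eqref{energy}, a minimizer $E$ satisfies
\begin{equation}\label{first}
\sum_i\left(s_i-\tfrac12|\vep|\right)P(E_i)\le\EE(E)\le\EE_*.
\end{equation}
For $\vep=0$, the isoperimetric inequality applied to each $\wh E_i$ shows that the minimizers are exactly the packings, as in \cite{ablw}.

\subsection{Pattern 2: One double bubble}

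Fix $i\ne j$ and a small $\vep_{ij}>0$. Define an angle $\alpha=\alpha_{ij}>0$ and a distance $\ell_{ij}$ by
\begin{equation}\label{angle}
\sigma_{ij}^2=s_i^2+s_j^2+2s_is_j\cos\alpha,\qquad
\ell_{ij}^2=\frac1{k_i^2}+\frac1{k_j^2}+\frac{2\cos\alpha}{k_ik_j}.
\end{equation}
If $|o_i-o_j|=\ell_{ij}$, then $\partial B_i$ and $\partial B_j$ meet along an $(n-2)$-sphere of radius
$$a=\sin\alpha\,\left(k_i^2+k_j^2+2k_ik_j\cos\alpha\right)^{-1/2}.$$
On it $\nabla\psi_i\cdot\nabla\psi_j=-\cos\alpha$, and hence $|s_i\nabla\psi_i-s_j\nabla\psi_j|=\sigma_{ij}$.

Let $K^{ij}$ be the cluster with the two chambers
$$K_i=B_i\cap\{s_i\psi_i<s_j\psi_j\},\qquad K_j=B_j\cap\{s_j\psi_j<s_i\psi_i\},$$
the rest of space being host. The common interface is a spherical cap of curvature $k_{ij}=(s_ik_i-s_jk_j)/\sigma_{ij}$. Its unit normal $\nu$, pointing out of $K_i$, satisfies
\begin{equation}\label{young}
\sigma_{ij}\,\nu=s_i\nabla\psi_i-s_j\nabla\psi_j .
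\end{equation}
At the junction this is Young's law, so $K^{ij}$ is a standard weighted double bubble. If $i=0$, its two bubbles are the core $K_j$ and the host.

\begin{theorem}[Lawlor \cite{lawlor}]\label{lawlorthm}
For three phases in $\R^n$ whose tensions satisfy the strict triangle inequalities, the standard weighted double bubble is, up to isometry, the unique minimizer of \eqref{weighted} with its volumes.
\end{theorem}

In \cite{lawlor} the result is stated for piecewise smooth competitors, and minimizers in the class of integral currents are shown to be piecewise smooth. It therefore applies to sets of finite perimeter.

Given radii $r_i$ and a cluster $F=(F_i)_{i\in J}$ with $J\subset I$, we define
\begin{equation}\label{lagr}
\LL(F)=\EE(F)-\sum_{i\in J}s_i\left(\frac{n-1}{r_i}\,|\wh F_i|+\omega_nr_i^{n-1}\right).
\end{equation}
This vanishes on disjoint balls of radii $r_i$. Among clusters with the same volumes, $\LL$ and $\EE$ differ by a constant. We call $\Gamma_{ij}=-\LL(K^{ij})$ the \emph{binding energy} of the pair.

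\begin{lemma}\label{binding}
Let $\kappa=k_i+k_j$ and $\bar s=s_is_j/(s_i+s_j)$. As $\vep_{ij}\to0$, locally uniformly in the radii and in $s_i,s_j$, the volume $d_{ij}=|B_i\setminus K_i|$ tends to zero together with its first derivatives in the radii. Moreover,
\begin{equation}\label{gamma}
\Gamma_{ij}=(1+o(1))\,\frac{\omega_{n-1}}{n+1}\,\bar s\kappa^2\left(\frac{2\vep_{ij}}{\bar s\kappa^2}\right)^{(n+1)/2}>0 .
\end{equation}
\end{lemma}

\begin{proof}
The signed volume under a small cap of curvature $k$ over a disk of radius $a$ is
$$V(a,k)=\int_{|y|<a}\frac{k(a^2-|y|^2)}{\sqrt{1-k^2|y|^2}+\sqrt{1-k^2a^2}}\,dy
=a^{n+1}k\left(\frac{\omega_{n-1}}{n+1}+O(a^2)\right),$$
and the last factor is smooth in $(a,k)$. Since $d_{ij}=V(a,k_i)-V(a,k_{ij})$, the first claim follows.

Apply the divergence theorem to $s_l\nabla\psi_l$ on $\wh K_l$, for $l=i,j$, and use \eqref{young}. This gives $\EE(K^{ij})=n\sum_ls_l|\wh K_l|/r_l$, and therefore
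$$\Gamma_{ij}=s_ik_id_{ij}+s_jk_jd_{ji}.$$
Now $k_i-k_{ij}\to s_j\kappa/(s_i+s_j)$, and symmetrically for $j$. By \eqref{angle}, $a\sim\alpha/\kappa$ and $\alpha^2\sim2\vep_{ij}/\bar s$. Substituting gives \eqref{gamma}.
\end{proof}

\subsection{Pattern 3: An assembly}

\begin{defn}\label{assembly}
Let $G$ be a graph on $I$. Consider balls $B_i$ such that $|o_i-o_j|=\ell_{ij}$ for $ij\in G$, the closures of $B_i$ and $B_j$ are disjoint for $ij\notin G$, and no three closures meet. The cluster
$$K_i=\{\,s_i\psi_i<0\ \text{ and }\ s_i\psi_i<s_j\psi_j\text{ for all }j\ne i\,\}$$
is called an assembly on $G$.
\end{defn}

An assembly differs from the union of its balls only in the disjoint lenses $B_i\cap B_j$, where it agrees with $K^{ij}$. Hence
\begin{equation}\label{additive}
\LL(K)=-\sum_{ij\in G}\Gamma_{ij},\qquad
|\wh K_i|=\omega_nr_i^n-\operatorname{sign}(k_i)\sum_{j:\,ij\in G}d_{ij}.
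\end{equation}

\begin{lemma}\label{exist}
Consider a packing with radii $\bar r$ and contact graph $G$. The following hold for $|\vep|$ small and for radii $r$ in a neighborhood of $\bar r$ which does not depend on $\vep$.
\begin{enumerate}
\item[(a)] If the packing is stress-free, there is an assembly on $G$ with radii $r$. Its centers tend to those of the packing as $r\to\bar r$ and $\vep\to0$.
\item[(b)] The volumes of an assembly on $G$ determine its radii.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the implicit function theorem for the equations $|o_i-o_j|^2=\ell_{ij}^2$, $ij\in G$. The other conditions in Definition~\ref{assembly} hold for the packing and are open. For (b), by \eqref{additive} and Lemma~\ref{binding} the map from radii to volumes is $C^1$-close to $r\mapsto(\omega_nr_i^n)_i$.
\end{proof}

\begin{lemma}\label{topology}
Let $|I|=3$, and let $K$ be an assembly on the complete graph whose balls are close to three mutually tangent balls with non-collinear centers. Then the host, together with the point at infinity in the free case, is a M\"obius image of the solid obtained by revolving a curvilinear triangle about a line which it does not meet.
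\end{lemma}

\begin{proof}
In the plane of the centers there is a unique point with the same power with respect to the three spheres. For tangent balls, this power is the squared distance to each of the three contact points. So it is positive, and it stays positive under perturbation. The circle in this plane centered at that point, with the power as squared radius, is orthogonal to all three spheres.

Send this circle to a line by an inversion. The three balls become rotationally symmetric about the line. View a meridian half-plane as the hyperbolic plane. The spheres trace three geodesics in it, which in the tangent case bound an ideal triangle. For the assembly they are nearby geodesics which cross pairwise. They therefore bound a compact triangle, whose interior is the section of the host.
\end{proof}

\section{The geometry of minimizers near a packing}

In this section $E$ denotes a sequence of minimizers with $\vep_{ij}>0$ and $|\vep|\to0$. We omit the index of the sequence, pass freely to subsequences, and make all assertions for sufficiently late terms. The data $s_i$ and $m_i$ may vary along the sequence, provided that a packing exists for each term and that the tensions $s_i$ and all finite volumes have positive limits. The limit radii are denoted by $\bar r_i$.

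Given a center $o_i$ and a radius $r_i$, we say that $F_i$ is \emph{the graph of $w$ over} $D\subset\Sp$ if
$$o_i+t\omega\in\wh F_i\iff t<r_i(1+w(\omega))\qquad\text{for }\omega\in D,\ t>0 .$$
For a packing, $Z_i\subset\Sp$ denotes the finite set of directions from the $i$th center to the contact points on the $i$th sphere.

\begin{lemma}\label{converge}
After translations, $E$ converges to a packing with centers $\bar o_i$ in the following sense. For some $\eta\to0$,
$$B(\bar o_i,\bar r_i-\eta)\subset\wh E_i\subset B(\bar o_i,\bar r_i+\eta).$$
Over each compact subset of $\Sp\setminus Z_i$, the set $E_i$ is the graph of a function which tends to zero in $C^1$.

In the free case, groups of chambers which drift infinitely far apart are translated separately. This is needed only if the contact graph of the limit is disconnected.
\end{lemma}

\begin{proof}
By \eqref{first} and \cite{fmp}, each $\wh E_i$ is $L^1$-close to a round ball of radius $\bar r_i$. We may assume that the differences of the centers converge or tend to infinity. In the limit, the corresponding $B_i$ are disjoint.

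We first recall Almgren's volume-fixing argument. On each $\partial B_i$ choose two small, separated balls away from the other $B_j$. In each of them choose a smooth, compactly supported vector field with nonzero flux through $\partial B_i$. Flowing along one such field for each $i$ changes the energy in a uniformly Lipschitz way. It changes the volumes by a map with bounded second derivatives, whose differential at zero tends to an invertible diagonal matrix. Hence there are $\Lambda,t_0>0$, independent of the term of the sequence, such that
\begin{equation}\label{almost}
\EE(E)\le\EE(F)+\Lambda\sum_i\big|\,|\wh F_i|-m_i\,\big|
\end{equation}
whenever the cluster $F$ agrees with $E$ outside a ball of radius $t_0$.

Let $v(t)=|E_i\cap B(x,t)|$, and give $E_i\cap B(x,t)$ to the host. For a.e.\ $t<t_0$, \eqref{almost} yields
$$(s_i-|\vep|)\,P(E_i;B(x,t))\le s_iv'(t)+\Lambda v(t).$$
By the isoperimetric inequality, after decreasing $t_0$, we get $v^{(n-1)/n}\le Cv'$. So $v(t)\ge ct^n$ for every $x$ in the support of $E_i$. With the $L^1$ convergence, this confines $E_i$ to an $o(1)$-neighborhood of $B_i$. In particular, drifting groups can be moved to a large fixed distance from one another without changing the energy.

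At a fixed positive distance from the balls $B_j$, $j\ne i$, only $E_i$ and the host are now present. There \eqref{almost} says that $E_i$ is a $(\Lambda/s_i,t_0)$-minimizer of perimeter. The density estimate for its complement gives the remaining inclusion, and the regularity theory gives the $C^1$ convergence.
\end{proof}

For a Lipschitz function $w$ on $D\subset\Sp$, let
\begin{align*}
q_D(w)&=\int_D\left[(1+w)^{n-2}\sqrt{(1+w)^2+|\nabla w|^2}-\frac{n-1}{n}(1+w)^n-\frac1n\right],\\
Q_D(w)&=\int_D\left[|\nabla w|^2-(n-1)w^2\right].
\end{align*}
We write $Q_D(\cdot,\cdot)$ for the bilinear form of $Q_D$. Distribute the constant $\omega_nr_i^{n-1}$ in \eqref{lagr} uniformly over the directions. If $F_i$ is the graph of $w$ over $D$ and has no contact there, then the cone over $D$ contributes $\beta_iq_D(w)$ to $\LL(F)$, where $\beta_i=s_ir_i^{n-1}$. The integrand of $q_D$ has no linear term, and Taylor's formula gives, for $w$ small in $W^{1,\infty}$,
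\begin{equation}\label{taylor}
\left|q_D(w)-\tfrac12Q_D(w)\right|\le C\|w\|_{W^{1,\infty}(D)}\|w\|_{H^1(D)}^2 .
\end{equation}

\begin{lemma}\label{form}
Let $Z\subset\Sp$ be finite. There are $R_0,c_0>0$ and $\zeta\in C^\infty(\Sp;[0,1])$ with the following properties. The points of $Z$ are more than $10R_0$ apart, $\zeta$ vanishes within distance $4R_0$ of $Z$, and:
\begin{enumerate}
\item[(a)] $Q_\Sp(\zeta)<0$.
\item[(b)] Let $D$ be obtained from $\Sp$ by removing, for each point of $Z$, a cap of radius $R\le R_0$ centered within distance $R_0$ of that point. If $w\in H^1(D)$ and $\int\zeta wp=0$ for every affine function $p$ on $\R^n$, then $Q_D(w)\ge c_0\|w\|^2_{H^1(D)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $n\ge3$, points of $\Sp$ have zero capacity. So there are smooth functions $\zeta_h$ with values in $[0,1]$ which vanish near $Z$ and tend to $1$ in $H^1(\Sp)$. They satisfy (a) for large $h$. Choose corresponding radii $R_{0,h}\to0$.

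Suppose that (b) fails for every large $h$, with $c_0=1/h$. We obtain domains $D_h$ and functions $w_h$ with $\|w_h\|_{H^1(D_h)}=1$ and $Q_{D_h}(w_h)\le1/h$. Extend $w_h$ into each cap of radius $R$ from the adjacent annulus of width $R$: subtract the mean on the annulus, reflect, cut off, and add the mean back. By the scale invariance of Poincar\'e's inequality, the extensions are bounded in $H^1(\Sp)$.

A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $w$. This limit is orthogonal to the affine functions and satisfies $Q_\Sp(w)\le0$. The next eigenvalue of $\Sp$ is $2n>n-1$, so $w=0$. Then $\int_{D_h}|\nabla w_h|^2\to0$ as well, which is a contradiction.
\end{proof}

Consider any sequence of balls $B_i$, with centers $o_i$ and radii $r_i$, which converges to a packing with contact graph $G$. Take $\zeta_i$ from Lemma~\ref{form} with $Z=Z_i$, and a common value of $R_0$.

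For $ij\in G$, let $e_{ij}$ be the unit vector parallel to $o_j-o_i$ which converges to the corresponding point of $Z_i$. We use polar coordinates $\omega=\cos\phi\,e_{ij}+\sin\phi\,\theta$, where $\theta\in\Sp^{n-2}$ is orthogonal to the line of centers. Let $C_{ij}(R)$ be the cone with vertex $o_i$ over the cap $\{\phi<R\}$. Let $D_i(R)$ be $\Sp$ with all these caps removed.

A sequence of families of sets $F_i$, $i\in J\subset I$, is called \emph{tame} if
$$B(o_i,r_i-\eta)\subset\wh F_i\subset B(o_i,r_i+\eta),\qquad\eta\to0 .$$
In a tame family, the closures of $F_i$ and $F_j$ can meet only if $ij\in G$, and only within $o(1)$ of the contact point. For fixed $R$, a fixed neighborhood of this point lies in $C_{ij}(R)\cap C_{ji}(R)$. Thus a tame cluster remains a cluster, with the same $\Sigma_{ij}$, under any tame change of the sets $F_i$ outside their cones.

The next lemma expresses the concavity of the area of a sphere as a function of its volume. It shows that errors in the volumes can be repaired at no cost in $\LL$.

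\begin{lemma}\label{inflate}
Let $F$ be a tame cluster such that each $F_i$ is the graph of $w_i$ over $D_i(3R_0)$, with $w_i\to0$ in $W^{1,\infty}$. Let $m_i'-|\wh F_i|\to0$. Then there are $\tau_i\to0$ such that replacing $w_i$ by $w_i+\tau_i\zeta_i$ gives a cluster $F'$ with $|\wh F_i'|=m_i'$, and
$$\LL(F')\le\LL(F)-c\sum_i\tau_i^2+C\sum_iQ_{D_i(3R_0)}(w_i,\zeta_i)^2+o(1)\sum_i\|w_i\|^2_{H^1(D_i(3R_0))}.$$
\end{lemma}

\begin{proof}
The derivative of the $i$th volume with respect to $\tau_i$ is bounded below, so the $\tau_i$ exist and tend to zero. By \eqref{taylor}, the change in $\LL$ is
$$\sum_i\beta_i\left[\tfrac12\tau_i^2Q_\Sp(\zeta_i)+\tau_iQ_{D_i(3R_0)}(w_i,\zeta_i)\right]+o(1)\sum_i\left(\tau_i^2+\|w_i\|_{H^1}^2\right).$$
We conclude by Lemma~\ref{form}(a) and Young's inequality.
\end{proof}

We return to the minimizers $E$ and choose their \emph{reference balls}. For $(o_i,r_i)$ near $(\bar o_i,\bar r_i)$, the set $E_i$ is the graph of a function $u_i$ away from $Z_i$. We require that
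\begin{equation}\label{orth}
\int_\Sp\zeta_iu_i\,p=0\qquad\text{for every affine function }p.
\end{equation}
These $n+1$ integrals are continuous in $(o_i,r_i)$, and they converge uniformly to the corresponding integrals for the limit sphere. The latter vanish at $(\bar o_i,\bar r_i)$ with invertible differential, because translations and dilations change the graph by affine functions to first order. By degree theory, \eqref{orth} has solutions $(o_i,r_i)\to(\bar o_i,\bar r_i)$.

We fix such solutions, and use these radii in $\LL$ and $\Gamma_{ij}$. Then $E$ is tame, and $u_i\to0$ in $C^1(D_i(R))$ for each fixed $R>0$. We write $\nabla^\perp$ for the part of the spherical gradient tangent to the parallels $\{\phi=\text{const}\}$. Sums over $(i,j)$ run over ordered pairs with $ij\in G$.

\begin{lemma}[Approximate symmetry of the contacts]\label{revolve}
There is a constant $C$ such that for each fixed $R_1\in(0,R_0)$, and all sufficiently late terms,
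$$\sum_{(i,j)}\int_{\{R_1<\phi<R_0\}}|\nabla^\perp u_i|^2\le C\delta^2,\qquad\text{where }\ \delta^2=\sum_i\|u_i\|^2_{H^1(D_i(R_0))}.$$
\end{lemma}

\begin{proof}
Fix $ij\in G$ and take the line of centers as axis. For a set $A$ of finite perimeter, let $A^\theta$ be the set of revolution generated by the section of $A$ with the meridian half-plane in direction $\theta$. Let $\nu^m$ be the projection of the unit normal of $A$ onto the meridian plane through the given point.

We use the slicing theorem for $BV$ functions \cite[Section 3.11]{afp} in cylindrical coordinates, noting that the axis is $\HH$-null. For a.e.\ $\theta$ the set $A^\theta$ has finite perimeter. Writing $\langle\cdot\rangle$ for the average over $\theta\in\Sp^{n-2}$, we have, for every rotationally symmetric open set $U$,
\begin{equation}\label{slice}
\big\langle P(A^\theta;U)\big\rangle=\int_{\partial^*A\cap U}|\nu^m|\,d\HH,\qquad
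\big\langle|A^\theta\cap U|\big\rangle=|A\cap U| .
\end{equation}
Near the contact point, $2\HH(\Sigma_{ij}\cap U)=P(E_i;U)+P(E_j;U)-P(E_i\cup E_j;U)$. Applying \eqref{slice} to these three sets shows that the average contact area of $E_i^\theta$ and $E_j^\theta$ is $\int_{\Sigma_{ij}}|\nu^m|$.

For a.e.\ $\theta$ we build a competitor $F^\theta$. In $C_{ij}(R_0)$, replace $E_i$ by $E_i^\theta$. Over $\{R_0\le\phi\le2R_0\}$, interpolate linearly in $\phi$ between the revolved graph $u_i(\cdot,\theta)$ and $u_i$. Do the same for $E_j$ with the same $\theta$, and change nothing else. The result is tame, uniformly in $\theta$. It is a cluster, because $E_i^\theta$ and $E_j^\theta$ are disjoint.

The squared $H^1$ norms of the interpolating graphs have average at most $C\delta^2$. So \eqref{taylor} and \eqref{slice} give
$$\big\langle\LL(F^\theta)\big\rangle\le\LL(E)+C\delta^2-\left(\min_ls_l-|\vep|\right)
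\left[\int_{\partial^*E_i\cap C_{ij}(R_0)}(1-|\nu^m|)+\int_{\partial^*E_j\cap C_{ji}(R_0)}(1-|\nu^m|)\right].$$
By Lemma~\ref{inflate}, $F^\theta$ can be made admissible at a cost of at most $C\delta^2$ in $\LL$. Hence $\LL(E)\le\LL(F^\theta)+C\delta^2$ by minimality, and the bracket is at most $C\delta^2$.

Finally, $1-|\nu^m|\ge\frac12(1-|\nu^m|^2)$. On the graph of $u_i$ over $\{R_1<\phi<R_0\}$, this is at least $\frac14|\nabla^\perp u_i|^2$ for late terms.
\end{proof}

\section{The weak adhesion regime}

\subsection{Expanding the energy in contacts}

The following lower bound has no error term. This is what allows us to identify minimizers exactly.

\begin{proposition}\label{split}
Let $E$ be as in Section 3, and let $G$ be the contact graph of its limit. For all sufficiently late terms,
$$\LL(E)\ge-\sum_{ij\in G}\Gamma_{ij}.$$
If equality holds, then $E$ is the assembly on $G$ formed by its reference balls.
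\end{proposition}

\begin{proof}
Let $\gamma\in(0,\min\{R_0,\frac12\})$ be a small number, to be fixed below. The constants $C$ and $c$ do not depend on $\gamma$, while the terms $o(1)$ may.

\medskip
\emph{Step 1. Choosing the cuts.} Since $\int_{\gamma^2}^\gamma dR/R=|\log\gamma|$, Lemma~\ref{revolve} provides $R\in(\gamma^2,\gamma)$ such that
\begin{equation}\label{cut}
\sum_{(i,j)}R\int_{\{\phi=R\}}|\nabla^\perp u_i|^2\,d\mathcal H^{n-2}\le\frac{C\|u\|^2}{|\log\gamma|},
\qquad\text{where }\ \|u\|^2=\sum_i\|u_i\|^2_{H^1(D_i(R))}.
\end{equation}
By \eqref{orth}, Lemma~\ref{form}(b) and \eqref{taylor},
\begin{equation}\label{stored}
\sum_i\beta_i\,q_{D_i(R)}(u_i)\ge c\|u\|^2 .
\end{equation}

\emph{Step 2. Closing up the spheres.} Fix $(i,j)$. Let $t(\phi)$ be the average of $u_i(\phi,\cdot)$, and put $t=t(R)$. There is $\phi'\in(R_0,2R_0)$ with $|t(\phi')|\le C\|u\|$. By the Cauchy--Schwarz inequality,
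$$|t-t(\phi')|^2\le C\|u\|^2\int_R^{2R_0}\phi^{2-n}\,d\phi\le CR^{2-n}\|u\|^2 .$$
Hence $R^{n-1}t^2\le C\gamma\|u\|^2$.

On $D_{ij}'=\{\phi>R\}$, the complement of this one cap, define
$$w_{ij}=t\,\frac{\cos\phi}{\cos R}+g,\qquad g(\phi,\theta)=(2-\phi/R)_+\,\big(u_i(R,\theta)-t\big).$$
Then $w_{ij}=u_i$ on $\{\phi=R\}$, $w_{ij}\to0$ in $W^{1,\infty}$, and $\|w_{ij}\|_{H^1}\le C(\gamma)\|u\|$.

The function $g$ has mean zero on each parallel, so the two summands are orthogonal for $Q_{D'_{ij}}$. Since $Q_\Sp(\cos\phi)=0$, we have
$$Q_{D'_{ij}}(\cos\phi)=-Q_{\{\phi<R\}}(\cos\phi)\le CR^{n-1}.$$
By Poincar\'e's inequality on $\Sp^{n-2}$,
$$Q_{D'_{ij}}(g)\le\int|\nabla g|^2\le CR\int_{\{\phi=R\}}|\nabla^\perp u_i|^2\,d\mathcal H^{n-2}.$$
With \eqref{cut} and \eqref{taylor}, we obtain
\begin{equation}\label{cost}
\sum_{(i,j)}\beta_i\,q_{D'_{ij}}(w_{ij})\le\left(C\gamma+\frac{C}{|\log\gamma|}+o(1)\right)\|u\|^2 .
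\end{equation}
Now fix $\gamma$ so small that the right side of \eqref{cost} is eventually at most half the right side of \eqref{stored}.

\medskip
\emph{Step 3. Comparing with double bubbles.} For $ij\in G$, let $\Pi^{ij}$ be the cluster with two chambers defined as follows. Its $i$th chamber agrees with $E_i$ in $C_{ij}(R)$ and is the graph of $w_{ij}$ over $D'_{ij}$. Its $j$th chamber is defined symmetrically. The rest of space is host.

The cones contribute the same amount to $\LL(E)$ as to $\sum_G\LL(\Pi^{ij})$. So \eqref{stored} and \eqref{cost} give
\begin{equation}\label{sum}
\LL(E)\ge\sum_{ij\in G}\LL(\Pi^{ij})+c\|u\|^2 .
\end{equation}

The volumes of $\Pi^{ij}$ differ by $o(1)$ from those of the double bubble $K^{ij}$ with radii $r_i,r_j$. Correct them by Lemma~\ref{inflate}, with parameters $\tau^{ij}\in\R^2$. On the support of $\zeta_i$, the function $w_{ij}$ is a multiple of the first harmonic $\cos\phi$, so the bilinear term in that lemma vanishes. By Theorem~\ref{lawlorthm}, the corrected cluster has $\LL\ge\LL(K^{ij})$. Therefore
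\begin{equation}\label{pair}
\LL(\Pi^{ij})\ge-\Gamma_{ij}+c|\tau^{ij}|^2-o(1)\|u\|^2 .
\end{equation}
Adding, we get, with a smaller $c>0$,
$$\LL(E)\ge-\sum_{ij\in G}\Gamma_{ij}+c\|u\|^2+c\sum_{ij\in G}|\tau^{ij}|^2 ,$$
which proves the inequality.

In the case of equality, $u_i=0$ on $D_i(R)$, and all $w_{ij}$ and $\tau^{ij}$ vanish. By \eqref{sum} and \eqref{pair}, each $\Pi^{ij}$ then has the volumes and the energy of $K^{ij}$. By the uniqueness in Theorem~\ref{lawlorthm}, it is congruent to $K^{ij}$. Its interfaces with the host contain open pieces of $\partial B_i$ and $\partial B_j$, so it is the double bubble formed by these two balls. Thus $E$ agrees with its reference balls outside the cones and with the $K^{ij}$ inside them, which is the claim.
\end{proof}

\subsection{Exact minimizers}

For stress-free packings there is a matching upper bound.

\begin{lemma}\label{upper}
Let $E$ be as in Section 3. If some packing with radii $\bar r$ is stress-free and has contact graph $G'$, then $\LL(E)\le-\sum_{ij\in G'}\Gamma_{ij}$ for all sufficiently late terms.
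\end{lemma}

\begin{proof}
By Lemma~\ref{exist}(a) there is an assembly on $G'$ whose radii are the reference radii of $E$. By \eqref{additive}, it has $\LL=-\sum_{G'}\Gamma_{ij}$, and its volumes are $m_i+o(1)$. Lemma~\ref{inflate}, with $w_i=0$, makes it admissible without increasing $\LL$.
\end{proof}

\begin{theorem}\label{spherical}
Let $n\ge3$, and let minimizers with $\vep_{ij}>0$ and $|\vep|\to0$ converge, as in Lemma~\ref{converge}, to a stress-free packing with contact graph $G$. Then all sufficiently late terms are assemblies on $G$. In particular, all their interfaces are pieces of spheres or hyperplanes.
\end{theorem}

\begin{proof}
Lemma~\ref{upper} with $G'=G$ gives equality in Proposition~\ref{split}.
\end{proof}

\begin{theorem}\label{complete}
Let $n\ge3$. Suppose that the volumes $m_i$ admit a packing in which every two balls are tangent and the centers are affinely independent. Then there is $\vep_0>0$, locally uniform in $(s_i)$ and $(m_i)$, with the following property. If $0<\vep_{ij}<\vep_0$ for all $i\neq j$, the minimizer of $\EE$ is unique up to isometry, and it is an assembly on the complete graph.
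\end{theorem}

\begin{proof}
By the implicit function theorem, the hypothesis persists for nearby volumes. Take any sequence of minimizers as in Section 3 whose data converge to the given ones. Let $G$ be the contact graph of the limit, and $G'$ the complete graph. Proposition~\ref{split} and Lemma~\ref{upper} give
$$-\sum_{ij\in G}\Gamma_{ij}\le\LL(E)\le-\sum_{ij\in G'}\Gamma_{ij}.$$
Every $\Gamma_{ij}$ is positive, so $G=G'$ and equality holds. Thus $E$ is eventually an assembly on $G'$, with radii tending to $\bar r$.

Given two such sequences for the same data, Lemma~\ref{exist}(b) shows that their radii eventually agree. Then all the distances $\ell_{ij}$ between centers agree, and the clusters are congruent. Since the sequences were arbitrary, the theorem follows.
\end{proof}

\begin{corollary}[Torus bubbles]\label{torus}
Consider three fluids in $\R^3$: two cores of volumes $m_1$ and $m_2$, and a host of volume $m_0-m_1-m_2$. Assume that
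$$m_1^{1/3}+m_2^{1/3}<m_0^{1/3}.$$
Then for all sufficiently small $\vep_{01},\vep_{02},\vep_{12}>0$, the least-energy cluster is unique up to isometry, and the following hold.
\begin{enumerate}
\item[(a)] It is the assembly of Definition~\ref{assembly} on the complete graph. Its six interfaces are spherical or planar.
\item[(b)] The host is a solid torus.
\item[(c)] It has a plane of symmetry but no axis of revolution.
\item[(d)] If $m_1=m_2$, $s_1=s_2$ and $\vep_{01}=\vep_{02}$, it has a second plane of symmetry, orthogonal to the first, which exchanges the cores and contains their interface.
\end{enumerate}
\end{corollary}

\begin{proof}
The assumption says that $\bar r_1+\bar r_2$, $\bar r_0-\bar r_1$ and $\bar r_0-\bar r_2$ are the sides of a nondegenerate triangle. So Theorem~\ref{complete} applies and gives uniqueness and (a). Lemma~\ref{topology} gives (b).

The plane of the three centers is a plane of symmetry. An axis of revolution would contain all three centers, which are not collinear. This proves (c). In (d), Lemma~\ref{exist}(b) gives $r_1=r_2$. The perpendicular bisector of $o_1o_2$ is then the required plane.
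\end{proof}

\begin{remark}\rm
The same proof works in $\R^n$ if $m_1^{1/n}+m_2^{1/n}<m_0^{1/n}$, and the host is then homeomorphic to $\R^2\times\Sp^{n-2}$. In the free case, the hypothesis of Theorem~\ref{complete} holds for any three volumes. By Lemma~\ref{topology}, three weakly adhesive droplets in $\R^3$ therefore always form a ring with a hole through the middle.
\end{remark}

\subsection{Second order limit}

We now take $n=3$ and any number of chambers. We fix $s_i$ and $m_i$, and let $\vep_{ij}=b_{ij}\,\epsilon$ with fixed $b_{ij}>0$ and $\epsilon\to0$. For a packing with contact graph $G$ and signed curvatures $\bar k_i$, define
$$\TT=\sum_{ij\in G}b_{ij}^2\left(\frac1{s_i}+\frac1{s_j}\right)\frac1{(\bar k_i+\bar k_j)^2}.$$
This takes finitely many values, so it has a maximum $\TT_{\max}$ over all packings. By \eqref{gamma}, $\sum_G\Gamma_{ij}=\pi\TT\epsilon^2+o(\epsilon^2)$ whenever the radii tend to $\bar r$.

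\begin{theorem}\label{second}
In $\R^3$, as $\epsilon\to0$,
$$\min\EE=\EE_*-\pi\,\TT_{\max}\,\epsilon^2+o(\epsilon^2).$$
Every sequence of minimizers has a subsequence which converges, after translations, to a packing with $\TT=\TT_{\max}$.
\end{theorem}

\begin{proof}
For the lower bound, let $E$ converge as in Lemma~\ref{converge} to a packing with value $\TT$. By the inequality of arithmetic and geometric means,
$$\EE(E)-\LL(E)=\sum_is_i\,\omega_3\left(\frac{2\bar r_i^3}{r_i}+r_i^2\right)\ge\EE_* .$$
Proposition~\ref{split} then gives $\EE(E)\ge\EE_*-\pi\TT\epsilon^2+o(\epsilon^2)$.

For the upper bound, take any packing, with balls $B_i$ and contact graph $G'$. Use its radii $\bar r_i$ in $\LL$, so that $\EE=\EE_*+\LL$ on admissible clusters. Fix $\gamma>0$.

For each $ij\in G'$ with $i<j$, translate $B_j$ along the line of centers by $O(\epsilon)$, so that it forms the double bubble $K^{ij}$ with $B_i$. Seen from $o_j$, the translated ball is the graph of a function $w$ with $\|w\|_{C^1}\le C\epsilon$ and $q_\Sp(w)=0$. Since points have zero capacity, there is a smooth function $\chi$ with values in $[0,1]$, supported in the cap of radius $R_0$ about $e_{ji}$, equal to $1$ on a smaller cap, and with $\|\chi\|_{H^1}^2\le\gamma$.

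Use $K^{ij}$ near the contact point, and the graph of $\chi w$ on the $j$th sphere. The contribution of this contact to $\LL$ is
$$\LL(K^{ij})+\beta_j\big(q_\Sp(\chi w)-q_\Sp(w)\big)\le-\Gamma_{ij}+C\gamma\epsilon^2 .$$
The modifications at different contacts are disjoint. By Lemma~\ref{inflate} with $w_i=0$, the volumes can be corrected without increasing $\LL$. Choosing a maximizing packing, and letting $\epsilon\to0$ and then $\gamma\to0$, we get the upper bound.

Comparing the two bounds shows that the limit of $E$ has $\TT=\TT_{\max}$. In the free case, a maximizing packing has a connected contact graph, since otherwise one component could be moved until it touches another. So no separate translations were needed in Lemma~\ref{converge}.
\end{proof}

Theorems~\ref{second} and \ref{spherical} together identify minimizers exactly whenever all maximizing packings are stress-free. This includes cases with more than $n+1$ bubbles.

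\begin{corollary}
In the free case in $\R^3$, take five droplets with equal $m_i$, equal $s_i$ and $\vep_{ij}=\epsilon$. For small $\epsilon>0$ the minimizer is unique up to isometry and relabelling. It is the assembly on the graph of the triangular bipyramid.
\end{corollary}

\begin{proof}
Here $\TT$ is proportional to the number of contacts. Five points of $\R^3$ cannot be equidistant, so there are at most nine contacts. Nine contacts force two regular tetrahedra with a common face.

This packing is stress-free, because each apex is joined to the common triangle along three independent directions. Theorems~\ref{second} and \ref{spherical} show that minimizers are assemblies on its graph for small $\epsilon$. By Lemma~\ref{exist}(b), the radii and the nine distances are determined. The apexes lie on opposite sides of the triangle, so the cluster is determined up to isometry.
\end{proof}

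\end{document}
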